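\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal M}
\newcommand{\Rm}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{Lower Bounds for the Time Dependence of Asymptotically Flat Vacuum Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a solution of the Einstein vacuum equations is stationary near infinity if it is asymptotically flat uniformly in time and its time-dependent part decays faster than $1/r$, each derivative gaining one more power. This covers time-periodic spacetimes with any positive rate of asymptotic flatness. Only six derivatives are controlled, and we need no asymptotic expansion, no regularity at null infinity and no condition on the mass.
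\end{abstract}

\section{Introduction and main results.}

Kenig, Ponce and Vega \cite{KPV}, extending \cite{EKPV}, proved that a non-trivial solution of an equation of KdV type cannot stay for all positive times below a traveling wave that decays too fast. They turn a spatial decay that is uniform in time into a space-time estimate, using a convex and asymptotically linear Carleman weight, a positive commutator, and cut-offs in time. Here we apply this idea to a question that goes back to Papapetrou \cite{P}: can the gravitational field far from an isolated system depend on time if the system does not radiate?

Let $r=|x|$ and $\M_R=\R_t\times\{x\in\R^3:r>R\}$, and let $\eta$ be the Minkowski metric. We write $f=O_k(r^{-a})$ if $|\partial^\alpha f|\le Cr^{-a-|\alpha|}$ uniformly in $t$, for all space-time derivatives of order $|\alpha|\le k$. We consider smooth Lorentzian metrics with $\operatorname{Ric}(g)=0$ on $\M_{R_0}$ such that, for some $\sigma>0$,
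\begin{equation}\label{H1}
g-\eta=O_6(r^{-\sigma}).
\end{equation}
Nothing is assumed in $r\le R_0$, which may contain matter or black holes.

\begin{theorem}\label{T1}
Assume \eqref{H1}, and that for all $t\in\R$ and $|\alpha|\le5$
\begin{equation}\label{H2}
|\partial^\alpha g(t,x)-\partial^\alpha g(0,x)|\le Cr^{-1-\sigma-|\alpha|}.
\end{equation}
Then $g$ is stationary near infinity. More precisely, there are $R_1$ and a $C^4$ diffeomorphism $X$ from $\M_{R_1}$ onto an open set containing $\M_{R_1+1}$ such that $|X(t,x)-(t,x)|\le Cr^{-\sigma}$ and $X^*g$ is independent of $t$. The field $X_*\partial_t$ is a timelike Killing field.
\end{theorem}

A basic example is $g=g_0+O_6(r^{-1-\sigma})$, where $g_0$ is a Schwarzschild metric or any time-independent metric satisfying \eqref{H1}. No recurrence in time is required. Another example is any metric that satisfies \eqref{H1} and is periodic in $t$, for instance one with a helical Killing field $\partial_t+c\,\partial_\phi$, $c\ne0$. For these \eqref{H2} follows from the mean value theorem. In the periodic case it is enough to know \eqref{H1} on a slab, in coordinates that need not be adapted to the period.

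\begin{theorem}\label{T2}
Let $g$ be a smooth vacuum metric that satisfies \eqref{H1} on $\{|t|<3T,\ r>R_0\}$. Let $\varphi$ be an isometric embedding of $\{|t|<T,\ r>R_0'\}$ into this slab, with
\begin{equation}\label{H3}
|\varphi(t,x)-(t+T,x)|+r|D\varphi(t,x)-I|\to0\qquad\text{as }r\to\infty.
\end{equation}
Then, for some $R_1$, there is a timelike Killing field on an open set containing $\{0\le t\le T,\ r>R_1\}$. Near $\{t=0,\ r>R_1\}$ the map $\varphi$ is its flow at time $T$.
\end{theorem}

Earlier results need information to all orders at infinity. After the work of Papapetrou and of Gibbons and Stewart \cite{GS}, Bi\v c\'ak, Scholtz and Tod \cite{BST} proved stationarity for periodic spacetimes that are analytic up to null infinity. The closest result is that of Alexakis and Schlue \cite{AS}, who removed analyticity. They assume a full expansion of the metric in powers of $1/r$ on a fundamental domain, and data that agree to leading order with a Kerr metric of positive mass. Without periodicity they also assume smoothness at null infinity. They note that the expansion is essential to their argument, and they raise the problem of placing the regularity assumption on the initial data alone.

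\begin{remark}
Theorem \ref{T2} does this, with finitely many derivatives and no expansion. Take smooth vacuum data on an end with $g_\Sigma-\delta=O_9(r^{-\sigma})$ and $k=O_8(r^{-1-\sigma})$. After rescaling an annulus $r\sim\rho$ to unit size, the data are $O(\rho^{-\sigma})$-close to flat in $H^9\times H^8$. Local existence and uniqueness in wave coordinates then give \eqref{H1} on $\{|t|<r/10\}$ for large $r$; compare \cite{CO}. Thus only \eqref{H3} remains, and it says that $\varphi$ is asymptotically a time translation.
\end{remark}

\begin{remark}
By the previous remark, \eqref{H1} and \eqref{H2} hold on bounded time intervals for all such data. The uniformity in time is therefore essential in Theorem \ref{T1}. Both time directions are needed already for the wave equation, as the solution $r^{-1}(t+r)^{-1}$ on $t\ge0$ shows.
\end{remark}

\begin{remark}
Conditions \eqref{H1}--\eqref{H2} express the absence of radiation quantitatively and for all times. We do not derive them from the constancy of the Bondi mass, and Theorem \ref{T1} does not contain the theorem of \cite{AS} on non-radiating spacetimes, which is local near spatial infinity. As in \cite{AS}, we do not extend the Killing field to the interior, where null geodesics may be trapped.
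\end{remark}

The proof has three ingredients. The first is a radial gauge fixed from infinity. In it the time derivative of the curvature satisfies a wave equation coupled to transport equations. Systems of this kind were used to extend Killing fields in \cite{AIK} and \cite{IK}, and from infinity in \cite{AS}.

The second is the positive commutator of \cite{KPV}, with weights that are asymptotically linear in $\log r$ and with a weight in time. This is Claim \ref{C3}. Related Carleman estimates for waves appear in \cite{ASS} and \cite{MST}.

The third replaces the asymptotic expansion. We show in Claim \ref{C4} that the decay of the curvature's time derivative improves by itself, until it reaches $e^{-c(\log r)^2}$. Away from time frequency zero we regularize the weight, as is done for eigenfunctions in \cite{FH}. Near frequency zero we use that the unknown is the time derivative of a bounded function. This fact excludes static multipoles, and it takes the place of the $L^2$ conservation law in \cite{KPV}.

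Both theorems are proved in Section \ref{S2}.

\section{Proof of Theorems \ref{T1} and \ref{T2}.}\label{S2}

We may assume $\sigma<1$. The constants $C,K,c$ may change from line to line. They depend only on $\sigma$, $R_0$ and the constants in \eqref{H1}--\eqref{H2}, and so does the large radius $R$, which is increased finitely many times. We put $s=\log r$ and $\omega=x/r$, and $\Omega$ denotes any of the three rotation fields. Forms are written in Cartesian components.

For large $r$ let $\bar e$ be the orthonormal frame obtained from $(\partial_\mu)$ by the Gram--Schmidt process. Let $\bar\theta$ be its coframe and $\bar\Gamma$ its matrix of connection forms. Given a local diffeomorphism $X$ and a field $\Lambda$ of Lorentz matrices, set
$$\theta=\Lambda^{-1}X^*\bar\theta,\qquad \Gamma=\Lambda^{-1}d\Lambda+\Lambda^{-1}(X^*\bar\Gamma)\Lambda .$$
These are an orthonormal coframe for $\hat g=X^*g$ and its connection forms. If $\Rm=(\Rm^a{}_{bcd})$ are the components of the curvature in this frame, then
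\begin{equation}\label{str}
d\theta=-\Gamma\wedge\theta,\qquad d\Gamma=-\Gamma\wedge\Gamma+\tfrac12\Rm_{cd}\,\theta^c\wedge\theta^d ,
\end{equation}
where the first two indices of $\Rm$ are regarded as matrix indices.

The theorems will follow from four claims.

\begin{claim}\label{C1}
There are $C^4$ maps $X,\Lambda$ on $\M_R$, with $|X-(t,x)|\le Cr^{-\sigma}$ and $DX-I=O_3(r^{-\sigma})$, such that
\begin{gather}
\theta-dx=O_3(r^{-\sigma}),\qquad \Gamma=O_3(r^{-1-\sigma}),\qquad \Rm=O_4(r^{-2-\sigma}),\label{bd}\\
u=\theta(\partial_r)\ \text{ and }\ v=\Gamma(\partial_r)\ \text{ are independent of }t.\label{gauge}
\end{gather}
\end{claim}

\underline{Proof} Define $u(x)$ and $v(x)$ as the values of $\bar\theta(\partial_r)$ and $\bar\Gamma(\partial_r)$ at $(0,x)$. Then \eqref{gauge} holds if, on each ray with $t$ and $\omega$ fixed,
\begin{equation}\label{ode}
\partial_rX=\bar e(X)\Lambda u,\qquad \partial_r\Lambda=\Lambda v-\bar\Gamma(X)[\partial_rX]\,\Lambda .
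\end{equation}
Write $X=(t,x)+\xi$, $\Lambda=I+q/r$, $y=(\xi,q)$ and $\hat\omega=(0,\omega)$. The system becomes $\partial_sy=My+G(t,x,y)$, where $My=(q\hat\omega,q)$ and
$$G=\Big(r\big(\bar e(X)\Lambda u-\hat\omega\big)-q\hat\omega,\ \ r^2\big(\Lambda v-\bar\Gamma(X)[\bar e(X)\Lambda u]\,\Lambda\big)\Big).$$
Let $Y$ stand for $\partial_s$ or $\Omega$. For $|y|\le1$ and $|\alpha|+|\beta|\le4$ we have
\begin{equation}\label{G}
|\partial_{t,y}^\alpha Y^\beta G|\le Cr^{-\sigma-(|\alpha|-1)_+}.
\end{equation}
For $\alpha\neq0$ this follows from \eqref{H1}. For $\alpha=0$ and $y=0$ it follows from \eqref{H2}, because $G(0,x,0)=0$. For $\alpha=0$ and $y\ne0$ we add $Y^\beta G(t,x,y)-Y^\beta G(t,x,0)$, which is $O(r^{-\sigma})$ by \eqref{H1}.

The matrices $e^{-s'M}$ and their derivatives in $\omega$ are bounded for $s'\ge0$. Hence the solutions with $y\to0$ at infinity are the fixed points of
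$$y(s)=-\int_0^\infty e^{-s'M}\,G\big|_{s+s'}\,ds'.$$
For large $R$ this is a contraction on $\{\sup|y|\le1\}$. So there is exactly one such solution, and $|y|\le Cr^{-\sigma}$.

Now differentiate the integral equation. The highest derivative of $y$ appears on the right with the small coefficient $\partial_yG$. In the other terms of $\partial_t^jY^\beta[G(t,x,y)]$, a derivative of $G$ of order $n$ in $(t,y)$ multiplies $n$ derivatives of $(t,y)$. The orders $j_i$ of these in $t$ add up to $j$, so $(n-1)_++\sum(j_i-1)_+\ge (j-1)_+$. By \eqref{G} and induction, $y$ is $C^4$ and
$$|\partial_t^jY^\beta y|\le Cr^{-\sigma-(j-1)_+},\qquad j+|\beta|\le4 .$$
In particular $\xi=O_4(r^{1-\sigma})$ and $\Lambda-I=O_4(r^{-\sigma})$, which give \eqref{bd}.

Finally, $\Lambda^T\eta\Lambda$ and $\eta$ both solve $\partial_rB=v^TB+Bv$, and they have the same limit at infinity. Since $v$ is integrable in $r$ they coincide, so $\Lambda$ is a Lorentz matrix.

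\medskip
From now on we use only \eqref{str}--\eqref{gauge} and $\operatorname{Ric}(\hat g)=0$. Put $\Box=\hat g^{\mu\nu}\partial_\mu\partial_\nu$ and $|z|_1=|z|+r|\partial z|$, and define
$$b=\partial_t\theta,\quad p=r\,\partial_t\Gamma,\quad W=\partial_t\Rm,\quad w=r^2W,\quad U=|b|_1+|p|_1,\quad Z=U+|w|_1 .$$
By \eqref{bd}, $Z\le Cr^{-1-\sigma}$. We want to show that $Z=0$ for large $r$. The decay will be measured by
$$[z]_\rho=\sup_{t\in\R}\Big(\rho^{-3}\int_{\rho<r<2\rho}|z(t,x)|^2dx\Big)^{1/2},\qquad\rho\ge R.$$
Fix an even Schwartz function $\phi$ on $\R$ with $\hat\phi=1$ on $[-1,1]$ and $\hat\phi=0$ outside $[-2,2]$. Let $\Pi_\nu$ be convolution in $t$ with $\phi_\nu=\nu\phi(\nu\,\cdot)$, and let $H_\nu=I-\Pi_\nu$.

\begin{claim}\label{C2}
For $r>R$, $\rho\ge R$ and $\nu>0$,
\begin{gather}
U(t,x)\le C\int_1^\infty\lambda^{\sigma/2}\,|w|_1(t,\lambda x)\,d\lambda,\label{tr}\\
|\Box W|\le Cr^{-4-\sigma}Z,\qquad [\Box H_\nu W]_\rho\le C\rho^{-4-\sigma}[Z]_\rho .\label{wave}
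\end{gather}
\end{claim}

\underline{Proof} Differentiate \eqref{str} in $t$ and contract with $\partial_s=r\partial_r$. By \eqref{gauge}, $b(\partial_s)=p(\partial_s)=0$. With $d_0=0$ and $d_1=d_2=d_3=1$, Cartan's formula gives
\begin{align*}
\partial_sb_\mu&=-d_\mu b_\mu+p_\mu u-rv\,b_\mu,\\
\partial_sp_\mu&=(1-d_\mu)p_\mu+[p_\mu,rv]+w_{cd}\,u^c\theta^d_\mu+r^2\Rm_{cd}\,u^cb^d_\mu .
\end{align*}
Apply $r\partial_\alpha$ to these equations and use $[\partial_s,r\partial_\alpha]=(1-d_\alpha)r\partial_\alpha$. The Euclidean norms $\mathbf b$ of $(b,r\partial b)$ and $\mathbf p$ of $(p,r\partial p)$ then satisfy
$$\partial_s\mathbf b\ge-(1+Cr^{-\sigma})\mathbf b-C\mathbf p,\qquad \partial_s\mathbf p\ge-Cr^{-\sigma}(\mathbf b+\mathbf p)-C|w|_1 .$$
Taking $\epsilon$ small and then $R$ large, we get
$$\partial_s\big(r^{1+\sigma/2}(\epsilon\mathbf b+\mathbf p)\big)\ge-Cr^{1+\sigma/2}|w|_1 .$$
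The function differentiated on the left tends to zero at infinity. Integration gives \eqref{tr}.

In vacuum the Bianchi identities imply that $\nabla^a\nabla_a\operatorname{Riem}$ is quadratic in $\operatorname{Riem}$. In our frame this reads $\Box\Rm=\mathcal N$. Here $\mathcal N$ is a combination, with coefficients that are smooth functions of $\theta$, of the products
$$\partial\theta\,\partial\Rm,\quad \Gamma\,\partial\Rm,\quad \partial\Gamma\,\Rm,\quad \partial\theta\,\Gamma\,\Rm,\quad \Gamma\,\Gamma\,\Rm,\quad \Rm\,\Rm .$$
By \eqref{bd}, $|\partial_t\mathcal N|\le Cr^{-4-\sigma}Z$ and $|\partial^2\Rm|\le Cr^{-4-\sigma}$. Also $|\partial_t\hat g^{\alpha\beta}|\le CZ$. This proves the first inequality in \eqref{wave}.

For the second, note that $\Pi_\nu W=\phi_\nu'*\Rm$ and $\int\phi_\nu'=0$. Therefore $\Box\Pi_\nu W(t)$ equals
$$\int\phi_\nu'(t')\Big(\mathcal N(t-t')-\mathcal N(t)+\big(\hat g^{\alpha\beta}(t)-\hat g^{\alpha\beta}(t-t')\big)\partial_\alpha\partial_\beta\Rm(t-t')\Big)dt'.$$
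The term in parentheses is bounded by $Cr^{-4-\sigma}|\int_{t-t'}^tZ|$, and $\int|t'\phi_\nu'(t')|dt'$ does not depend on $\nu$. Minkowski's inequality finishes the proof.

\medskip
We come to the Carleman estimate. Integrals without a differential, and the norm $\|\cdot\|$, refer to the measure $dt\,ds\,d\omega$. Let $V_0=r\partial_t$ and $V_1=\partial_s$, and let $V_2,V_3,V_4$ be the rotation fields. These fields are antisymmetric, and $|Vz|$ is comparable to $r|\partial z|$. For the Minkowski metric, $r^{5/2}\Box\, r^{-1/2}=-V_0^2+V_1^2+\dots+V_4^2-\frac14$. Hence, by \eqref{bd},
$$\cP:=r^{5/2}\Box\,r^{-1/2}=\sum_{j,k}V_ja^{jk}V_k-\tfrac14+\mathcal E .$$
Here $(a^{jk})$ is symmetric, and both $(a^{jk})-\operatorname{diag}(-1,1,1,1,1)$ and $Va^{jk}$ are $O(r^{-\sigma})$. The operator $\mathcal E$ is of order one in the $V_j$, with coefficients $O(r^{-\sigma})$. We set $N=\sum_ka^{1k}V_k$.

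For $L\ge1$ and $t_0\in\R$ define
$$\varrho=(L^2+r^2)^{1/2},\qquad \zeta=\frac{r^2}{\varrho^2},\qquad m=\Big(\frac{\varrho}{\varrho^2+(t-t_0)^2}\Big)^{1/2}.$$
Thus $m$ localizes to a time window of length $\varrho$, and $\int m^2dt=\pi$.

\begin{claim}\label{C3}
Let $\tau\ge5/2$, and let $h(s)$ be smooth with $5/2\le h'\le2\tau$ and $|h''|\le2\tau$. Let $\psi\in C^2$ vanish for $r\le R$. Assume that $f=e^hm\psi$, $Vf$ and $F=e^hm\cP\psi$ are in $L^2$. Then, for $0\le\kappa\le1$,
\begin{align}
\int h'(Nf)^2+\tfrac12(V_0f)^2+h'h''f^2&\le C\int\frac{F^2}{h'}+C\int\Big(\tau^2(r^{-\sigma}+\zeta)+\frac{(h'')^2}{h'}\Big)f^2,\label{c1}\\
\int r^{-\kappa}|Vf|^2&\le C\int r^{-\kappa}\big((V_0f)^2+\tau^2f^2\big)+C\tau^{-2}\|F\|^2,\label{c2}\\
\int r^{-\sigma}f^2&\le C\int r^{-\sigma}(Nf)^2 .\label{c3}
\end{align}
The constants are independent of $\tau$, $h$, $L$ and $t_0$, and they remain valid when $R$ is increased.
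\end{claim}

We defer the proof to the end of the section. The claim will be applied to each component of $\psi$, together with the pointwise bound
\begin{equation}\label{pt}
e^hm(|\psi|+|V\psi|)\le C(|Vf|+\tau|f|).
\end{equation}
Below, $\chi$ is a fixed smooth function that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.

\begin{claim}\label{C4}
$[Z]_\rho\le Ce^{-c(\log\rho)^2}$ for all $\rho\ge R$.
\end{claim}

\underline{Proof} Let $C_\gamma=\sup_{\rho\ge R}\rho^\gamma[Z]_\rho$. We know that $C_{1+\sigma}\le C$. We shall prove that
\begin{equation}\label{rec}
C_{\gamma+\sigma/4}\le K^\gamma C_\gamma+K^{\gamma^2},\qquad\gamma\ge1+\sigma,
\end{equation}
with $K$ independent of $\gamma$. By induction, $C_\gamma\le K_1^{\gamma^2}$ for $\gamma=1+\sigma+n\sigma/4$ and a large $K_1$. The claim follows by choosing $\gamma$ close to $\log\rho/(2\log K_1)$.

Assume $C_\gamma<\infty$. We write $Q$ for any quantity bounded by $K^\gamma C_\gamma+K^{\gamma^2}$. With a large constant $K_0$, and for $0<\nu\le1$, set
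$$\tau=\gamma+\tfrac32+\tfrac78\sigma,\qquad R_\tau=R+(K_0\tau^2)^{1/\sigma},\qquad L=K_0\tau/\nu .$$

\underline{\sc Step \rm 1}. We estimate $H_\nu W$, uniformly in $\nu$. For $L'\ge L$ apply Claim \ref{C3} with
$$\psi=r^{1/2}\chi(r/R_\tau)H_\nu W,\qquad h=\tau s-\tfrac12\big(\tau-\tfrac52\big)\log\big(1+r^2/L'^2\big).$$
We have $5/2\le h'\le\tau$ and $|h''|\le2\tau\zeta$. The integrability assumptions hold because $e^h=O(r^{5/2})$ for fixed $L'$, and $\psi=O_2(r^{-5/2-\sigma})$. So \eqref{c1} gives
\begin{equation}\label{s1}
\|Nf\|^2+\|V_0f\|^2\le C\|F\|^2+C\tau^2\int(r^{-\sigma}+\zeta)f^2 .
\end{equation}
By \eqref{c3}, $\tau^2\int r^{-\sigma}f^2\le CK_0^{-1}\|Nf\|^2$.

For the term with $\zeta$ we use that $\Pi_{\nu/2}\psi=0$, that is,
$$\psi(t)=\int\phi_{\nu/2}(t')\big(\psi(t)-\psi(t-t')\big)dt'.$$
Since $m(t)\le(1+\nu|t'|)\,m(t-t')$, it follows for each $x$ that $\|m\psi\|_{L^2_t}\le C\nu^{-1}\|m\partial_t\psi\|_{L^2_t}$. Also $|\partial_tm|\le m/L$. Hence $\|f\|_{L^2_t}\le C\nu^{-1}\|\partial_tf\|_{L^2_t}$ if $K_0$ is large, and
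$$\tau^2\int\zeta f^2\le\tau^2L^{-2}\int r^2f^2\le CK_0^{-2}\|V_0f\|^2 .$$
We fix $K_0$ so that the last integral in \eqref{s1} is absorbed. Then \eqref{c3}, \eqref{c2} and \eqref{pt} give
\begin{equation}\label{s2}
\int r^{-\sigma}e^{2h}m^2(|\psi|+|V\psi|)^2\le C\tau^2\|F\|^2 .
\end{equation}

To bound $\|F\|$, use $e^h\le r^\tau$ and \eqref{wave}. On a shell $\rho<r<2\rho$ the weight $m$ is comparable to its value at $r=\rho$. Summing over dyadic $\rho\ge R_\tau$, we get
$$\|F\|^2\le C\,4^\tau C_\gamma^2\sum_\rho\rho^{2\tau-3-2\sigma-2\gamma}+C(2R_\tau)^{2\tau}\le Q^2 .$$
Here the exponent of $\rho$ is $-\sigma/4$, and the last term comes from the derivatives of $\chi$. We can now let $L'\to\infty$ in \eqref{s2}.

Define the averaged norms
$$\|z\|_{\rho,l}=\sup_{t_0}\Big(l^{-1}\rho^{-3}\int_{|t-t_0|<l}\int_{\rho<r<2\rho}|z|^2dx\,dt\Big)^{1/2}.$$
If $\rho<r<2\rho$ and $|t-t_0|<l=L+\rho$, then $m^2\ge c/l$. So \eqref{s2} bounds $\|\,|H_\nu W|_1\|_{\rho,l}$ by $Q\rho^{-\tau-1/2+\sigma/2}$ when $\rho\ge2R_\tau$. If $\nu\le1/\rho$, then $1/\nu\le l/2\le C\tau/\nu$. Shortening the window costs a factor $C\tau^{1/2}$, and we obtain
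\begin{equation}\label{s3}
\|\,|H_\nu W|_1\|_{\rho,1/\nu}\le Q\rho^{-\gamma-2-3\sigma/8},\qquad\rho\ge2R_\tau,\quad\nu\le1/\rho .
\end{equation}

\underline{\sc Step \rm 2}. We sum over frequencies. Let $\rho\ge2R_\tau$, $\nu_j=2^{-j}/\rho$ and $J=\lceil\gamma\log_2\rho\rceil$. Then
$$W=H_{\nu_0}W+\sum_{j=0}^{J-1}\Pi_{2\nu_j}\big(H_{\nu_{j+1}}-H_{\nu_j}\big)W+\Pi_{\nu_J}W .$$
The rapid decay of $\phi$ gives $[\Pi_{2\nu}z]_\rho\le C\|z\|_{\rho,1/\nu}$, and $r\partial_\alpha$ commutes with $\Pi_\nu$. So \eqref{s3} controls all terms except the last. For that one we use that $W$ is a time derivative:
$$|\Pi_{\nu_J}W|_1=|\phi_{\nu_J}'*\Rm|_1\le C\nu_Jr^{-2}\le C\rho^{-\gamma-1}r^{-2}.$$
Since $J\le C\gamma\rho^{\sigma/8}$, we conclude that
\begin{equation}\label{s4}
\|\,|W|_1\|_{\rho,\rho}\le Q\rho^{-\gamma-2-\sigma/4}.
\end{equation}

\underline{\sc Step \rm 3}. We return to fixed times. Multiply $W$ by a cut-off at scale $\rho$, supported in $\{|t-t_0|<\rho/2,\ \rho/2<r<4\rho\}$, and apply the energy inequality for $\Box$. Its constant is uniform because $\rho|\partial\hat g|\le C$ on this set. We get
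$$[\,|W|_1]_\rho\le C\sum_{\rho'\in\{\rho/2,\rho,2\rho\}}\Big(\|\,|W|_1\|_{\rho',\rho'}+\rho^2[\Box W]_{\rho'}\Big).$$
With \eqref{s4} and \eqref{wave}, this gives $[\,|w|_1]_\rho\le Q\rho^{-\gamma-\sigma/4}$ for $\rho\ge4R_\tau$. The same bound holds for $R\le\rho\le4R_\tau$, because $Z\le C$ and $(4R_\tau)^{\gamma+1}\le K^{\gamma^2}$. Finally \eqref{tr} and $\gamma\ge1+\sigma$ give
$$[U]_\rho\le C\int_1^\infty\lambda^{\sigma/2}[\,|w|_1]_{\lambda\rho}\,d\lambda\le Q\rho^{-\gamma-\sigma/4}.$$
This proves \eqref{rec}, and with it the claim.

\medskip
We can now complete the proof of Theorem \ref{T1}. Let $\kappa=\sigma/2$, and let $c_0$ be the constant $c$ of Claim \ref{C4}. For large $L$ choose $t_0=0$ and
$$\tau=\frac{c_0}{16}\log L,\qquad h'=\tau(2-r^{-\kappa}),\qquad h(\log2R)=0,\qquad\psi=r^{1/2}\chi(r/R)W .$$
This weight is convex and asymptotically linear in $s$, with $h'h''\ge\kappa\tau^2r^{-\kappa}$ and $(h'')^2/h'\le\tau r^{-\sigma}$. By Claim \ref{C4} and \eqref{wave}, the integrability assumptions of Claim \ref{C3} hold.

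We fix $R$ so large that the terms with $r^{-\sigma}$ in \eqref{c1} are absorbed by $h'h''f^2$. For $r\le\sqrt L$ we have $\zeta\le L^{-1/2}r^{-\kappa}$, so for large $L$ this part of the term with $\zeta$ is absorbed too. Using also \eqref{c2}, we find
\begin{equation}\label{f1}
\int r^{-\kappa}\big(|Vf|^2+\tau^2f^2\big)\le\frac C\tau\|F\|^2+C\tau^2\int_{r>\sqrt L}f^2 .
\end{equation}

The last term is bounded independently of $L$. Indeed, $e^h\le r^{2\tau}$ for $r\ge2R$, and $\tau\le\frac{c_0}8\log\rho$ for $\rho\ge\sqrt L$. By Claim \ref{C4} that term is at most a dyadic sum
$$C\tau^2\sum_{\rho\ge\sqrt L}(2\rho)^{4\tau}e^{-2c_0(\log\rho)^2}\le C\tau^2\sum_{\rho\ge\sqrt L}e^{-c_0(\log\rho)^2}\le C .$$
The region $R<r<2R$ contributes at most $C$ to $\|F\|^2$, because $h\le0$ there.

Put $\Phi=e^hm\,r^{-(3+\kappa)/2}$. From \eqref{f1}, \eqref{pt} and \eqref{wave} we obtain
$$\int_{r>2R}\Phi^2|w|_1^2\le\frac C\tau\int_{r>2R}\Phi^2Z^2+C .$$
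Since $\partial_s\log\Phi\ge\tau-3$, inequality \eqref{tr} gives
$$(\Phi U)(s)\le C\int_0^\infty e^{-(\tau-5)s'}(\Phi|w|_1)(s+s')\,ds'.$$
By Young's inequality, $\int_{r>2R}\Phi^2U^2\le C\int_{r>2R}\Phi^2|w|_1^2$. All these integrals are finite. For large $L$ we can therefore absorb the term with $C/\tau$, and
$$\int_{r>2R}\Phi^2Z^2\le C .$$

Let $R_1=2Re^{16/c_0}$. For $r>R_1$ we have $e^{2h}\ge(r/2R)^{2\tau}\ge L^2$. On a fixed compact set, $m^2\ge1/(3L)$ for large $L$. Letting $L\to\infty$, we conclude that $Z=0$ on $\M_{R_1}$. In particular $\partial_t\theta=0$, so $\hat g$ does not depend on $t$ there.

After increasing $R_1$, the bounds on $X$ in Claim \ref{C1} and the contraction principle show that $X$ is injective on $\M_{R_1}$ and that its image contains $\M_{R_1+1}$. The field $X_*\partial_t=\partial_t+O(r^{-\sigma})$ is timelike. This proves Theorem \ref{T1}.

\medskip
\underline{Proof of Theorem \ref{T2}} By scaling we may take $T=4$. On the slab, \eqref{H2} follows from \eqref{H1}. The proof of Claim \ref{C1} therefore produces $X$ and $\Lambda$ for $|t|<2T$ and $r>R$.

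In terms of the frame $E=\bar e(X)\Lambda$, system \eqref{ode} reads
$$\partial_rX=Eu,\qquad\nabla_{\partial_rX}E=Ev .$$
It is invariant under isometries, and $u,v$ do not depend on $t$. Fix $|t|<3T/4$, and take $R$ large. Then $X'=\varphi(X(t,\cdot))$ and
$$\Lambda'=\bar\theta(X')\,D\varphi\,\bar e(X)\,\Lambda(t,\cdot)$$
also solve \eqref{ode}. Since $X'-X$ is bounded, $\bar\theta(X')\bar e(X)=I+O(r^{-1-\sigma})$. Together with \eqref{H3}, this gives $X'-(t+T,x)\to0$ and $r(\Lambda'-I)\to0$. By the uniqueness shown in the proof of Claim \ref{C1},
$$X(t+T,x)=\varphi(X(t,x)),\qquad E(t+T,x)=D\varphi\,E(t,x).$$
Hence $\theta$, $\Gamma$ and $\Rm$ are $T$-periodic on $-3T/4<t<7T/4$. Their periodic extensions to $\M_R$ satisfy \eqref{str}--\eqref{gauge} and define a vacuum metric. The argument above shows that $\partial_t\theta=0$ for large $r$. Thus $X_*\partial_t$ is a timelike Killing field, and by the last display its flow at time $T$ is $\varphi$.

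\medskip
Only the Carleman estimate is left.

\underline{Proof of Claim \ref{CL3ref}}\label{CL3ref-dummy}
\end{document}

%% continuation of the text above (proof of Claim 3 and references)

\underline{Proof of Claim \ref{C3}} We may assume that $\psi$ has compact support. Indeed, the cut-offs $1-\chi((t^2+r^2)/n^2)$ have bounded $V$-derivatives, so we can pass to the limit by dominated convergence.

Let $\mu=\log m$. Then
$$\partial_s\mu=\zeta\Big(\frac12-\frac{\varrho^2}{\varrho^2+(t-t_0)^2}\Big),\qquad V_0\mu=-\frac{r(t-t_0)}{\varrho^2+(t-t_0)^2}.$$
Hence $|\partial_s\mu|\le\zeta/2$, $|V_0\mu|\le\zeta^{1/2}/2$ and $|V_jV_k\mu|\le C\zeta^{1/2}$. Conjugation by $e^hm$ replaces $V_j$ by $V_j-V_j(h+\mu)$. We get $F=S_hf+A_hf+\mathcal F$, where
$$S_h=\sum_{j,k}V_ja^{jk}V_k+a^{11}(h')^2-\tfrac14,\qquad A_h=-2h'N-h''.$$
The operator $S_h$ is symmetric, and $A_h$ is antisymmetric up to a term $O(\tau r^{-\sigma})$. The main part of the remainder $\mathcal F$ is $-2\partial_s\mu\,Nf+2V_0\mu\,V_0f$, and
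\begin{equation}\label{err}
|\mathcal F|\le|Nf|+|V_0f|+Cr^{-\sigma}|Vf|+C\tau(r^{-\sigma}+\zeta^{1/2})|f| .
\end{equation}

To prove \eqref{c2}, multiply $F$ by $r^{-\kappa}f$ and integrate by parts. This gives
$$\int r^{-\kappa}\sum_{j,k}a^{jk}V_jf\,V_kf\le C\int r^{-\kappa}\big(\tau|f||Vf|+\tau^2f^2+|F||f|\big).$$
For large $R$ we have $\sum a^{jk}V_jfV_kf\ge\frac12|Vf|^2-2(V_0f)^2$. So \eqref{c2} follows from the Cauchy--Schwarz inequality.

To prove \eqref{c3}, note that $\operatorname{div}N=\sum V_ka^{1k}=O(r^{-\sigma})$, and that
$$\int(\sigma a^{11}-\operatorname{div}N)\,r^{-\sigma}f^2=2\int r^{-\sigma}f\,Nf .$$
For large $R$ the factor in parentheses is at least $\sigma/2$, and \eqref{c3} follows.

For \eqref{c1} we compute the commutator of $S_h$ and $N$. Write $q_h=a^{11}(h')^2-\frac14$. Integration by parts gives
\begin{align*}
-\int S_hf\,Nf={}&\sum_{j,k}\int a^{jk}V_kf\,[V_j,N]f-\frac12\sum_{j,k}\int\big(Na^{jk}+a^{jk}\operatorname{div}N\big)V_jf\,V_kf\\
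&+\frac12\int\big(Nq_h+q_h\operatorname{div}N\big)f^2 .
\end{align*}
The field $\partial_s$ commutes with $V_1,\dots,V_4$, and $[V_0,\partial_s]=-V_0$. Hence $[V_j,N]=-\delta_{j0}V_0+O(r^{-\sigma})V$. Moreover $a^{00}=-1+O(r^{-\sigma})$ and $Nq_h=2h'h''+O(\tau^2r^{-\sigma})$. Therefore
$$-\int S_hf\,Nf\ge\int(V_0f)^2+h'h''f^2-C\int r^{-\sigma}\big(|Vf|^2+\tau^2f^2\big).$$
Multiplying $F=S_hf+A_hf+\mathcal F$ by $-Nf$, we arrive at
\begin{align*}
\int2h'(Nf)^2+(V_0f)^2+h'h''f^2\le{}&\int\big(|F|+|h''f|+|\mathcal F|\big)|Nf|\\
&+C\int r^{-\sigma}\big(|Vf|^2+\tau^2f^2\big).
\end{align*}
By \eqref{err},
$$|\mathcal F||Nf|\le\tfrac{17}8(Nf)^2+\tfrac14(V_0f)^2+Cr^{-\sigma}|Vf|^2+C\tau^2(r^{-\sigma}+\zeta)f^2 .$$
Also
$$(|F|+|h''f|)|Nf|\le\tfrac1{10}h'(Nf)^2+C\,\frac{F^2+(h'')^2f^2}{h'} .$$
Since $h'\ge5/2$, we have $\frac{17}8+\frac1{10}h'\le h'$. So these terms leave $h'(Nf)^2+\frac34(V_0f)^2+h'h''f^2$ on the left.

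Finally we estimate $\int r^{-\sigma}|Vf|^2$ by \eqref{c2} with $\kappa=\sigma$. The resulting term $CR^{-\sigma}\|V_0f\|^2$ is absorbed for large $R$, and $\tau^{-2}\le2/h'$. This gives \eqref{c1} and completes the proof of Claim \ref{C3}.

\end{document}

% Typesetting note: before compiling, delete the line containing "CL3ref" and the first
% \end{document} just after it. The paper continues with the proof of Claim 3.
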